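\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\bf The exact range of exponents for radial asymptotics at isolated singularities of a nonlinear biharmonic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonnegative solutions of
$$\Delta^2u=u^p\qquad\text{in } B_1\setminus\{0\}\subset\R^n,$$
where $n\ge5$ and $p>1$. H.~Yang proved that, for $\frac n{n-4}<p<\frac{n+4}{n-4}$, either the singularity is removable or $|x|^{4/(p-1)}u(x)$ tends to a positive constant. We show that this alternative holds for all solutions if and only if $\frac n{n-4}<p<\frac{n+3}{n-5}$ and $p\ne\frac{n+4}{n-4}$. No growth bound, symmetry, finite energy or sign of $\Delta u$ is assumed. For supercritical exponents we prove the corresponding sharp result for $(-\Delta)^mu=u^p$ with any $m\ge2$.
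\end{abstract}

\section{Introduction and main results}

This paper concerns the behavior at the origin of nonnegative solutions of
\begin{equation}\label{Bi}
\Delta^2u=u^p\qquad\text{in } B_1\setminus\{0\},
\end{equation}
where $B_1$ is the unit ball of $\R^n$, $n\ge5$ and $p>1$. The singularity is called removable if $u$ extends to a classical solution in $B_1$.

For $-\Delta u=u^p$ with $\frac n{n-2}<p<\frac{n+2}{n-2}$, Gidas--Spruck \cite{GS} and Caffarelli--Gidas--Spruck \cite{CGS} showed that every positive singular solution is asymptotic to the radial homogeneous one. Bidaut-V\'eron and V\'eron \cite{BV} treated supercritical exponents, assuming that $|x|^{2/(p-1)}u$ is bounded. The fourth order version of the subcritical result is due to Yang.

\medskip
\noindent{\bf Theorem A} (\cite{Y}) {\it Let $n\ge5$, $\frac n{n-4}<p<\frac{n+4}{n-4}$, and let $u\in C^4(B_1\setminus\{0\})$ be a nonnegative solution of \eqref{Bi} whose singularity is not removable. Then $u$ solves the equation in $B_1$ in the sense of distributions and, with $\alpha=\frac4{p-1}$,
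\begin{equation}\label{Beh}
\lim_{x\to0}|x|^{\alpha}u(x)=\big[\alpha(\alpha+2)(n-2-\alpha)(n-4-\alpha)\big]^{\frac1{p-1}}.
\end{equation}}

Under the sign condition $-\Delta u\ge0$, the cases $p<\frac n{n-4}$, $p=\frac n{n-4}$ and $p=\frac{n+4}{n-4}$ were studied by Soranzo \cite{So}, Andrade--do \'O \cite{AO} and Jin--Xiong \cite{JX}, respectively. Wei--Yang--Yang \cite{WYY} and Huang--Li--Pu \cite{HLP} recently showed that this sign condition can fail when $p=\frac{n+4}{n-4}$. For $p>\frac{n+4}{n-4}$, radial solutions were analysed by Gazzola--Grunau \cite{GG} and Ferrero--Grunau \cite{FG}. Guo--Wei--Yang \cite{GWY} constructed nonradial homogeneous solutions for $\frac{n+3}{n-5}<p<p_c(n-1)$, where $p_c$ is the fourth order Joseph--Lundgren exponent. To our knowledge, the isolated singularities of \eqref{Bi} had not been classified for any supercritical exponent.

The first obstacle is the bound $u\le C|x|^{-4/(p-1)}$. In \cite{Y} it comes from the Liouville theorem for entire solutions, which is false for supercritical $p$. The symmetry theorem applied there to blow-up limits is not available either. We overcome both difficulties and determine all exponents for which Theorem A holds.

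\begin{theorem}\label{T1}
Let $n\ge5$ and $p>1$. The following are equivalent.
\begin{itemize}
\item[(a)] For every nonnegative solution $u\in C^4(B_1\setminus\{0\})$ of \eqref{Bi}, either the singularity is removable or $|x|^{4/(p-1)}u(x)$ has a finite positive limit as $x\to0$.
\item[(b)] $\displaystyle\frac n{n-4}<p<\frac{n+3}{n-5}$ and $\displaystyle p\ne\frac{n+4}{n-4}$, where $\frac{n+3}{n-5}=\infty$ if $n=5$.
\end{itemize}
When (b) holds, every solution is a distribution solution in $B_1$, and every solution with a nonremovable singularity satisfies \eqref{Beh}.
\end{theorem}

Our arguments for supercritical exponents apply to
\begin{equation}\label{Po}
(-\Delta)^mu=u^p\qquad\text{in } B_1\setminus\{0\},\qquad m\ge2,\quad n>2m.
\end{equation}
From now on $\alpha=\frac{2m}{p-1}$ and $a_j=\alpha+2j$. For an integer $N\ge 2m$ let $p_S(N)=\frac{N+2m}{N-2m}\in(1,\infty]$ and
$$
d_N=N-2m-2\alpha,\qquad P_N(\lambda)=\prod_{j=0}^{m-1}(a_j-\lambda)(a_j+d_N+\lambda).
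$$
Then $p>p_S(N)$ if and only if $d_N>0$. In that case we put $C_N=P_N(0)^{1/(p-1)}$.

\begin{theorem}\label{T2}
Let $p_S(n)<p<p_S(n-1)$ and let $u\in C^{2m}(B_1\setminus\{0\})$ be a nonnegative solution of \eqref{Po}. Then $u$ is a distribution solution in $B_1$, and either the singularity is removable or
$$\lim_{x\to0}|x|^\alpha u(x)=C_n.$$
\end{theorem}

\begin{theorem}\label{T3}
Let $m\ge2$, $n\ge2m+2$ and $p\ge p_S(n-1)$. There are positive nonconstant functions $\omega_k\in C^\infty(\Sp)$, with $\max\omega_k\to\infty$, such that $|x|^{-\alpha}\omega_k(x/|x|)$ solves $(-\Delta)^mu=u^p$ in $\R^n\setminus\{0\}$.
\end{theorem}

\begin{remark}
To prove Theorem \ref{T2} we cut the superlevel sets of $u$ into parallel segments. The interaction of two segments through the fundamental solution has a sign determined by their midpoints. This fact belongs to the theory of continuous Steiner symmetrization; see Brock \cite{Br} and Carrillo--Hittmeir--Volzone--Yao \cite{CHVY}. It was used in \cite{OA} to prove the subcritical H\'enon--Lane--Emden conjecture. Here we bound the total interaction across a hyperplane that misses the singularity. The bound improves under blow-up exactly when $p<p_S(n-1)$.
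\end{remark}

\begin{remark}
The case $p=p_S(n-1)$ of Theorem \ref{T3} is a familiar consequence of conformal invariance. For larger $p$ we follow the idea of Dancer--Guo--Wei \cite{DGW} and Guo--Wei--Yang \cite{GWY}, who desingularize a solution that is singular along a line. We replace the line by a subspace whose dimension depends on $p$. This removes the restriction $p<p_c(n-1)$, and a count of sign changes handles all $m$. We do not classify the possible singular behaviors for $p\ge p_S(n-1)$.
\end{remark}

Section 2 collects three preliminary lemmas. Theorem \ref{T2} is proved in Section 3, and Theorems \ref{T3} and \ref{T1} in Section 4.

\section{Preliminaries}

Let $\Gamma(x)=c_{n,m}|x|^{2m-n}$, $c_{n,m}>0$, be the fundamental solution of $(-\Delta)^m$. Note that $\alpha p=\alpha+2m$, and that $p>\frac n{n-2m}$ means $\alpha p<n$. The first lemma is the usual test function estimate; compare \cite[Lemma 3.1]{Y}.

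\begin{lemma}\label{Weak}
Let $p>\frac n{n-2m}$ and let $u\ge0$ solve \eqref{Po}. Then $u$ is a distribution solution in $B_1$, and
\begin{equation}\label{Mor}
\int_{B_r(x)}u^p\le C(n,m,p)\,r^{n-\alpha p}\qquad\text{whenever } \overline{B_{2r}(x)}\subset B_1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $q\ge\frac{2mp}{p-1}$. If $\eta\in C_c^\infty(B_1\setminus\{0\})$ and $0\le\eta\le1$, then $|\Delta^m\eta^q|\le C\eta^{q/p}\sum_{i=1}^{2m}|\nabla^i\eta|^{2m/i}$. Testing the equation with $\eta^q$ and using H\"older's inequality gives
$$\int u^p\eta^q\le C\sum_{i=1}^{2m}\int|\nabla^i\eta|^{\alpha p/i}.$$
Let $\eta_\ve$ be a standard cut-off which vanishes in $B_\ve$ and equals $1$ outside $B_{2\ve}$. Take for $\eta$ the product of $\eta_\ve$ and a standard cut-off of $B_r(x)$ in $B_{2r}(x)$. The right side is at most $C(r^{n-\alpha p}+\ve^{n-\alpha p})$, and \eqref{Mor} follows as $\ve\to0$. For $\varphi\in C_c^\infty(B_1)$, test the equation with $\eta_\ve\varphi$. The terms containing derivatives of $\eta_\ve$ are bounded by $C\ve^{-2m}\int_{B_{2\ve}}u\le C\ve^{n-\alpha p}\to0$.
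\end{proof}

\begin{lemma}\label{Rem}
Under the same assumptions, if $|x|^\alpha u(x)\to0$ as $x\to0$, then the singularity is removable.
\end{lemma}

\begin{proof}
For $0<\tau<n-2m$ we have $\Gamma*|x|^{-\tau-2m}=c_\tau|x|^{-\tau}$. Fix $0<\gamma<2m/p$, so that $\gamma<\alpha<n-2m$. Choose $r<1/4$ such that $\max\{c_\alpha,c_\gamma\}|x|^{2m}u^{p-1}\le\frac12$ in $B_r$. By Lemma \ref{Weak}, $u-\Gamma*(u^p1_{B_{1/2}})$ is smooth in $B_{1/2}$. Hence, for some $M$,
\begin{equation}\label{Rep}
u\le\Gamma*(u^p1_{B_r})+M\qquad\text{in }B_r .
\end{equation}
The bound $u\le A|x|^{-\alpha}+2M|x|^{-\gamma}$ holds in $B_r$ for some $A$. By \eqref{Rep}, it implies the same bound with $A/2$ in place of $A$. Thus $u\le2M|x|^{-\gamma}$. Since $\gamma p<2m$, \eqref{Rep} now shows that $u$ is bounded, and elliptic regularity finishes the proof.
\end{proof}

In $\R^N\setminus\{0\}$ we have $(-\Delta)^m|x|^{\lambda-\alpha}=P_N(\lambda)|x|^{\lambda-\alpha-2m}$. So $|x|^{-\alpha}w(\ln|x|)$ solves $(-\Delta)^mu=u^p$ there if and only if
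\begin{equation}\label{EF}
P_N(\partial_t)w=w^p\qquad\text{in }\R .
\end{equation}
The next proof extends the radial form of the monotonicity formula of \cite{Y}.

\begin{lemma}\label{ODE}
Let $0<d_N\le1$ and let $w\not\equiv0$ be a bounded nonnegative solution of \eqref{EF}. Then $w\to C_N$ and $w^{(i)}\to0$ for $1\le i\le2m$ as $t\to+\infty$. Moreover, either $w\equiv C_N$ or $w\to0$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Write $P_N(\lambda)=\sum K_i\lambda^i$. The odd polynomial $P_N(\lambda)-P_N(-\lambda)$ has degree at most $2m-1$. Its value at $a_j$, $0\le j<m$, is $-\prod_i(a_i+a_j)(2i-2j+d_N)$, which has sign $(-1)^{j+1}$. It therefore equals $-c\lambda\prod_{j=1}^{m-1}(r_j^2-\lambda^2)$ with $c>0$ and $a_{j-1}<r_j<a_j$. Hence $(-1)^iK_{2i+1}<0$ for $0\le i<m$.

The expressions $w^{(2i)}w'$ for $1\le i\le m$, and $w^{(2i+1)}w'-(-1)^i(w^{(i+1)})^2$ for $0\le i<m$, are derivatives of quadratic forms in $w',\dots,w^{(2m-1)}$. Multiplying \eqref{EF} by $w'$, we find such a form $Q$ for which
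$$
E=Q+H(w),\qquad H(w)=\frac{K_0}2w^2-\frac{w^{p+1}}{p+1},
$$
satisfies $E'=\sum_{i=0}^{m-1}|K_{2i+1}|(w^{(i+1)})^2$.

By interior estimates the translates of $w$ are precompact in $C^{2m}_{loc}(\R)$. So $E$ is bounded and $w'\in L^2(\R)$. Every limit of translates at $\pm\infty$ is thus a constant solution, that is, $0$ or $C_N$. By connectedness the limits $w(\pm\infty)$ exist, and the derivatives tend to zero. If $w$ is not constant, then $H(w(-\infty))<H(w(+\infty))$. Since $H(0)=0<H(C_N)$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{T2}}

In this section $0<d_n<1$ and $u$ is a fixed nonnegative solution of \eqref{Po}. Constants may depend on $u$. Let $T=\max\{u^p:\frac14\le|x|\le\frac34\}$. Define $f=(u^p-T)_+$ in $B_{3/4}$ and $f=0$ elsewhere. Then $f$ is continuous in $\R^n\setminus\{0\}$ and vanishes outside $B_{1/4}$. By Lemma \ref{Weak},
\begin{equation}\label{Th}
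\Theta(x,r):=r^{\alpha p-n}\int_{B_r(x)}f\le C\qquad\text{for all }x\in\R^n,\ r>0 .
\end{equation}
Also $(-\Delta)^m(u-\Gamma*f)=\min\{u^p,T\}$ is bounded in $B_{3/4}$, so
\begin{equation}\label{uh}
u=\Gamma*f+h,\qquad h\in C^1(\overline{B_{1/2}}).
\end{equation}
No sign information on $h$ will be needed.

Fix $e\in\Sp$. For $z\in e^\perp\setminus\{0\}$ and $\tau>0$, we call the components of $\{f>\tau\}\cap(z+\R e)$ the \emph{chords} over $z$ at level $\tau$. A chord $I$ is an open segment. We write $|I|$ for its length and $c_I$ for the $e$-coordinate of its midpoint. At both endpoints $u^p=T+\tau$, so
\begin{equation}\label{Bal}
\int_I\partial_eu=0 .
\end{equation}
Define a measure $\nu$ on the segments parallel to $e$ by
$$\int\Phi\,d\nu=\int_{e^\perp}\int_0^\infty\sum_I\Phi(I)\,d\tau\,dz,$$
where the sum is over the chords over $z$ at level $\tau$. For a Borel set $\mathcal A$ of segments, let $f_{\mathcal A}(x)$ be the measure of the set of $\tau\in(0,f(x))$ for which the chord through $x$ at level $\tau$ belongs to $\mathcal A$. The endpoint coordinates of this chord are semicontinuous in $(x,\tau)$, so these objects are measurable. By Fubini's theorem,
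\begin{equation}\label{Cake}
\int_{\R^n}\varphi f_{\mathcal A}=\int_{\mathcal A}\Big(\int_I\varphi\Big)d\nu(I),\qquad f_{\mathcal A}+f_{\mathcal A^c}=f .
\end{equation}
The key estimate says that the chords in a small ball have almost aligned midpoints.

\begin{lemma}\label{Key}
For every ball $B$ of radius $r$,
$$\iint_{I,J\subset B}|I||J|(c_I-c_J)^2\,d\nu(I)\,d\nu(J)\le Cr^{n-2m+3}.$$
\end{lemma}

\begin{proof}
Almost every pair $I,J$ lies on two lines at a distance $\ell>0$. For such a pair let
$$F(I,J)=-\int_{x\in I}\int_{y\in J}\partial_e\Gamma(x-y).$$
Let $\Lambda$ be the convolution of the indicator functions of the centered intervals of lengths $|I|$ and $|J|$. It is even, nonincreasing on $[0,\infty)$, and has integral $|I||J|$. If $c=c_I-c_J\ge0$, then
$$
F(I,J)=(n-2m)c_{n,m}\int_0^\infty\frac{\xi\,[\Lambda(\xi-c)-\Lambda(\xi+c)]}{(\ell^2+\xi^2)^{(n-2m+2)/2}}\,d\xi\ge0 .
$$
The numerator is nonnegative and its integral is $c|I||J|$. Where it is positive, $\ell^2+\xi^2=|x-y|^2$ for some $x\in I$, $y\in J$. Therefore
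\begin{equation}\label{Low}
F(I,J)\ge C^{-1}r^{2m-n-2}|I||J|(c_I-c_J)\qquad\text{if } I,J\subset B,\ c_I\ge c_J .
\end{equation}

Fix $s\ne0$. Let $g=f_{\{c_I>s\}}$ if $s>0$, and $g=f_{\{c_I\le s\}}$ if $s<0$. Each chord counted in $g$ has its midpoint outside $B_{|s|}$, so its level is less than $\sup_{|x|\ge|s|}f$. Hence $g$ is bounded, whatever the behavior of $u$ at the origin. Since $\nabla\Gamma\in L^1_{loc}$,
$$\iint g(x)f(y)|\nabla\Gamma(x-y)|\,dx\,dy<\infty,$$
and the following integrals converge absolutely. By \eqref{Bal} and \eqref{Cake}, $\int g\,\partial_eu=0$. Since $\partial_e\Gamma$ is odd, $\int g\,(\partial_e\Gamma*g)=0$. So \eqref{uh} gives
$$\int g\,\big(\partial_e\Gamma*(f-g)\big)=-\int g\,\partial_eh .$$
Using \eqref{Cake} in both variables, we obtain
$$
\iint_{c_I>s\ge c_J}F(I,J)\,d\nu\,d\nu=\Big|\int g\,\partial_eh\Big|\le\|f\|_{L^1}\|\nabla h\|_{L^\infty(B_{1/2})}.
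$$
The integrand on the left is nonnegative. Keep only the pairs in $B$, apply \eqref{Low}, and integrate in $s$ over the interval $\{x\cdot e:x\in B\}$, which has length $2r$.
\end{proof}

For $|x_k|\le\frac14$ and $r_k\to0^+$, the \emph{blow-up at $(x_k,r_k)$} is the sequence
$$u_k(x)=r_k^\alpha u(x_k+r_kx),\qquad f_k(x)=r_k^{\alpha p}f(x_k+r_kx).$$

\begin{lemma}\label{Blow}
Along a subsequence, $u_k\to U$ and $f_k\to U^p$ in $L^1_{loc}(\R^n)$. Either $U\equiv0$, or
\begin{equation}\label{Prof}
U(x)=|x-x_*|^{-\alpha}w(\ln|x-x_*|)
\end{equation}
for some $x_*\in\R^n$, where $w$ is as in Lemma \ref{ODE} with $N=n$.
\end{lemma}

\begin{proof}
{\it Step 1: Weak limits.} By \eqref{Th} we may assume that $f_k$ converges weakly to a Radon measure $\mu$ with $\mu(B_r(x))\le Cr^{n-\alpha p}$. Summing over dyadic annuli gives $\int_{|y|>L}\Gamma(x-y)f_k(y)\,dy\le CL^{-\alpha}$ for $|x|\le L/2$, and the same holds for $\mu$. The potentials of $f_k1_{B_L}$ are bounded in $W^{1,1}_{loc}$. By \eqref{uh}, it follows that $u_k\to U:=\Gamma*\mu$ in $L^1_{loc}$, and almost everywhere along a subsequence. Since $u_k^p-f_k\to0$ locally uniformly, $f_k\to U^p$ almost everywhere. If $\mu=0$ we are done, so assume $\mu\ne0$.

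Let $Z_R(e)=\{x:\operatorname{dist}(x,\R e)\le R\}$. Since $\alpha p>1$,
$$\int_{\Sp}\mu(Z_R(e))\,de\le C(R)\int(1+|x|)^{1-n}d\mu<\infty .$$
So almost every $e$ is \emph{good}, in the sense that $\mu(Z_R(e))<\infty$ for all $R$.

\smallskip
{\it Step 2: Symmetry in a good direction $e$.} Let $\nu_k$ be the chord measure of $f_k$. Rescaling Lemma \ref{Key} gives
\begin{equation}\label{Var}
\iint_{I,J\subset B_L}|I||J|(c_I-c_J)^2d\nu_k\,d\nu_k\le Cr_k^{2(\alpha p-n)-2}(Lr_k)^{n-2m+3}=C(L)\,r_k^{1-d_n},
\end{equation}
which tends to zero. Let $f_{k,L}=(f_k)_{\{I\subset B_L\}}$ and $L>R$. A chord which meets $B_R$ and is not contained in $B_L$ lies in $Z_R(e)$ and satisfies $|I\cap B_R|\le\frac{2R}{L-R}|I\cap B_L|$. Hence
\begin{equation}\label{Long}
\limsup_{k\to\infty}\int_{B_R}(f_k-f_{k,L})\le\frac{2R}{L-R}\,\mu(Z_R(e)).
\end{equation}
In particular $\liminf_k\int f_{k,L_0}>0$ for some $L_0$. Let $s_k$ be the mean of $c_J$ over $\{J\subset B_{L_0}\}$ with respect to $|J|\,d\nu_k$. Along a subsequence, which may depend on $e$, we have $s_k\to s$. By \eqref{Var} and the inequalities of Jensen and Cauchy--Schwarz,
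\begin{equation}\label{Cen}
\int_{I\subset B_L}|I|\,|c_I-s|\,d\nu_k\to0\qquad\text{for every }L .
\end{equation}
Let $H_e=\{x\cdot e=s\}$ and $I^*=I+(s-c_I)e$. By \eqref{Long} and \eqref{Cen}, for every $\varphi\in C_c^\infty(\R^n)$,
$$\lim_{L\to\infty}\limsup_{k\to\infty}\Big|\int\varphi\,d\mu-\int_{I\subset B_L}\Big(\int_{I^*}\varphi\Big)d\nu_k\Big|=0 .$$
Now $\int_{I^*}\varphi=0$ if $\varphi$ is odd with respect to $H_e$, and $\int_{I^*}\partial_e\varphi\ge0$ if $\varphi\ge0$ is supported in $\{x\cdot e>s\}$. Thus $\mu$ is symmetric with respect to $H_e$, and $\partial_e\mu\le0$ in $\{x\cdot e>s\}$.

\smallskip
{\it Step 3: Radial symmetry.} Almost every orthonormal basis consists of good directions. Fix one such basis $e_1,\dots,e_n$ and a subsequence along which \eqref{Cen} holds for each $e_i$. The hyperplanes $H_{e_i}$ meet at a point $x_*$, and $\mu$ is invariant under $x\mapsto2x_*-x$.

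Suppose $x_*\notin H_e$ for some good $e$. The mirror image $x_*+te$ of $x_*$, with $t\ne0$, is then a second center of symmetry. So $\mu$ is invariant under translation by $2te$, which contradicts $0<\mu(Z_R(e))<\infty$ for large $R$. Hence every $H_e$ contains $x_*$. Good directions are dense, so $\mu$ is radial about $x_*$. Since $\mu$ has no atoms, it follows that $\mu(H_e)=0$.

\smallskip
{\it Step 4: Strong convergence.} Let $e$ be one of the $e_i$, and let $|t|\le1$, $0<\delta\le1$. Then
$$\int_{B_R}|f_k(x+te)-f_k(x)|\,dx\le2\int_{I\cap B_{R+1}\ne\emptyset}\min\{|t|,|I|\}\,d\nu_k .$$
The chords with $|I|\ge\delta$ in this integral satisfy $|I\cap B_{R+2}|\ge\delta$, so they contribute at most $C(R)|t|/\delta$. The others lie in $B_{R+2}$. Among these, the chords with $|c_I-s|\ge\delta$ contribute $o(1)$ by \eqref{Cen}, and the rest lie within distance $2\delta$ of $H_e$. So for $t_0\le1$,
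\begin{multline*}
\limsup_{k\to\infty}\sup_{|t|\le t_0}\int_{B_R}|f_k(x+te)-f_k(x)|\,dx\\
\le\frac{C(R)t_0}\delta+2\mu\big(\overline{B_{R+2}}\cap\{|x\cdot e-s|\le2\delta\}\big).
\end{multline*}
The right side tends to zero as first $t_0\to0$ and then $\delta\to0$. By the Kolmogorov--Riesz theorem, $(f_k)$ is precompact in $L^1_{loc}$. Hence $f_k\to U^p$ in $L^1_{loc}$ and $\mu=U^p\,dx$.

By Steps 2 and 3, $U$ is radial and nonincreasing about $x_*$. The growth bound on $\mu$ then gives $U\le C|x-x_*|^{-\alpha}$. Since $U=\Gamma*U^p$, it is a classical solution away from $x_*$, and \eqref{Prof} follows.
\end{proof}

Write $\Theta_U(x,r)=r^{\alpha p-n}\int_{B_r(x)}U^p$. By Lemma \ref{ODE}, every nonzero limit $U$ satisfies
\begin{equation}\label{Inf}
\lim_{R\to\infty}\Theta_U(0,R)=\Theta_*:=\frac{|\Sp|\,C_n^p}{n-\alpha p}.
\end{equation}
We deduce that concentration at one scale persists at larger scales.

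\begin{lemma}\label{Prop}
For every $\ve\in(0,\Theta_*)$ there is $\delta>0$ with the following property. If $|x|\le\frac14$, $0<\rho\le r\le\delta$ and $\Theta(x,\rho)\ge\ve$, then $\Theta(x,r)\ge\delta$.
\end{lemma}

\begin{proof}
Otherwise there are $x_k$ and $\rho_k\le r_k\to0$ with $\Theta(x_k,\rho_k)\ge\ve$ and $\Theta(x_k,r_k)\to0$. Increasing $\rho_k$, we may assume that $\Theta(x_k,\rho_k)=\ve$ and $\Theta(x_k,\cdot)\le\ve$ on $[\rho_k,r_k]$. From $\ve\le(r_k/\rho_k)^{n-\alpha p}\Theta(x_k,r_k)$ we get $r_k/\rho_k\to\infty$. A limit $U$ of the blow-up at $(x_k,\rho_k)$ thus satisfies $\Theta_U(0,1)=\ve$ and $\Theta_U(0,R)\le\ve$ for all $R\ge1$. This contradicts \eqref{Inf}.
\end{proof}

\begin{lemma}\label{Up}
We have $u(x)\le C|x|^{-\alpha}$ in $B_{1/2}\setminus\{0\}$.
\end{lemma}

\begin{proof}
Suppose that $z_k\to0$ and $|z_k|^\alpha u(z_k)\to\infty$. Let $y_k$ maximize $(\frac12|z_k|-|y-z_k|)^\alpha u(y)$ over $|y-z_k|\le\frac12|z_k|$. Put
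$$D_k=\tfrac12|z_k|-|y_k-z_k|,\qquad \rho_k=u(y_k)^{-1/\alpha}.$$
Then $D_k/\rho_k\to\infty$, $D_k\le|y_k|\to0$, and $u\le2^\alpha u(y_k)$ in $B_{D_k/2}(y_k)$. The functions $u_k$ of the blow-up at $(y_k,\rho_k)$ are bounded in $B_2$ and equal $1$ at the origin. By interior estimates they are equicontinuous in $B_1$, so $\liminf_k\Theta(y_k,\rho_k)>0$. Lemma \ref{Prop} gives $\delta>0$ such that, for large $k$,
$$\Theta(y_k,r)\ge\delta\qquad\text{for }\rho_k\le r\le\delta .$$
Letting $k\to\infty$, we also get $\Theta(0,r)\ge\delta$ for $0<r\le\delta$.

Now let $U$ be a limit of the blow-up at $(0,|y_k|)$, along a subsequence for which $y_k/|y_k|\to\theta$. Since $\rho_k/|y_k|\to0$, we have $\Theta_U(\theta,r)\ge\delta$ and $\Theta_U(0,r)\ge\delta$ for all $r>0$. So $U$ is unbounded near both $\theta$ and $0$. But by Lemma \ref{Blow}, $U$ is locally bounded away from a single point.
\end{proof}

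\begin{proof}[Proof of Theorem \ref{T2}]
The first assertion is contained in Lemma \ref{Weak}. By Lemma \ref{Up} and interior estimates, a convergent blow-up at $(0,r_k)$ converges uniformly on $\Sp$.

If $\Theta(0,r)\to0$ as $r\to0$, then all such limits vanish. Hence $|x|^\alpha u\to0$, and the singularity is removable by Lemma \ref{Rem}. Otherwise Lemma \ref{Prop} gives $\Theta(0,r)\ge\delta>0$ for all small $r$, so every limit satisfies $\Theta_U(0,r)\ge\delta$ for all $r>0$. In \eqref{Prof} we must then have $x_*=0$, and $w$ cannot tend to zero at $-\infty$. By Lemma \ref{ODE}, $U=C_n|x|^{-\alpha}$. Since this holds for every limit, $|x|^\alpha u\to C_n$.
\end{proof}

\section{Proofs of Theorems \ref{T3} and \ref{T1}}

Let $d_n\ge1$. The function $|x|^{-\alpha}\omega(x/|x|)$ solves $(-\Delta)^mu=u^p$ if and only if
\begin{equation}\label{Sph}
\cP\omega:=\prod_{j=0}^{m-1}(-\Delta_\theta+A_j)\,\omega=\omega^p\quad\text{on }\Sp,\qquad A_j=a_j(n-2-a_j)>0 .
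\end{equation}
The only positive constant solution is $C_n$. It is therefore enough to find an unbounded family of positive smooth solutions.

In Lemmas \ref{Roots}--\ref{Lin} we assume $d_n>1$. Let $N$ be the integer with $0<d_N\le1$, so that $2m<N\le n-1$. Put $P=P_N$ and $\beta=d_N/2$. Write $\theta=(\theta',\theta'')\in\R^N\times\R^{n-N}$ and $\rho=|\theta'|=\sin s$, with $0\le s\le\frac\pi2$. \emph{All functions on the sphere will depend only on $\rho$.} They can be regarded as radial functions of $\theta'$, and on them
\begin{equation}\label{Lap}
\Delta_\theta=\Delta_{\R^N}-(\rho\partial_\rho)^2-(n-2)\rho\partial_\rho=M^{-1}\partial_sM\partial_s,
\end{equation}
where $M=\sin^{N-1}s\,\cos^{n-N-1}s$. The function $\omega_*=C_N\rho^{-\alpha}$ corresponds to the solution $C_N|x'|^{-\alpha}$, so it solves \eqref{Sph} in $\{\rho>0\}$. We will smooth it out near $\{\rho=0\}$.

The zeros of $P$ are $-\beta\pm b_j$, where $b_j=a_j+\beta$. By a \emph{root} we mean a solution of $P(\lambda)=pP(0)$ with $\im\lambda\ge0$. For a root $\lambda$ put
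$$\iota(\lambda)=\frac1\pi\sum_{P(\gamma)=0}\arg(\lambda-\gamma),\qquad \arg\in[0,\pi].$$
This is an integer, because $P(\lambda)$ is real and nonzero.

\begin{lemma}\label{Roots}
Each vertical line contains at most one root, and nonreal roots are simple. The strip $-\beta\le\re\lambda\le0$ contains exactly one root, of the form $\lambda_*=-\beta+i\xi_*$ with $\xi_*>0$. Moreover $\iota(\lambda_*)=m$, while $\iota(\lambda)>m$ if $\re\lambda<-\beta$ and $\iota(\lambda)<m$ if $\re\lambda>-\beta$.
\end{lemma}

\begin{proof}
The zeros of $P$ are real. So $|P|$ increases strictly with $\im\lambda\ge0$, and $P'$ has only real zeros. This gives the first sentence.

Write $\lambda+\beta=\zeta=\tau+i\xi$, so that $P(\lambda)=\prod(b_j^2-\zeta^2)$. Since $\prod(a_j+2)=p\prod a_j$,
$$\prod b_j^2<\prod(a_j+2)(a_j+2\beta)=pP(0).$$
Hence there is a root with $\tau=0$ and $\xi>0$, and real roots satisfy $|\zeta|>b_0$. If $0<\tau\le\beta$ and $\xi>0$, then an argument of $\overline{P(\lambda)}$ is
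$$\sum_j\big[\arg(b_j-\tau+i\xi)-\arg(b_j+\tau+i\xi)\big].$$
This lies in $(0,\pi)$, because the intervals $[b_j-\tau,b_j+\tau]$ are disjoint. So such a $\lambda$ is not a root.

For $\xi>0$, the sum $\arg(\zeta-b_j)+\arg(\zeta+b_j)$ decreases strictly in $\tau$ and equals $\pi$ at $\tau=0$. For a real root, $\iota(\lambda)$ is the number of zeros of $P$ larger than $\lambda$, and $|\zeta|>b_0$. The last assertion follows in both cases.
\end{proof}

Since $p>p_S(N)$, the equation $(-\Delta)^mW=W^p$ has a positive smooth radial solution $W$ in $\R^N$; see \cite{LGZ,Vi}, and \cite{GG} for $m=2$. Every positive entire solution satisfies $-\Delta W>0$ by \cite[Theorem 3.1]{WX}, so $W$ is decreasing. Applying \eqref{Mor} to the rescalings of $W$, we see that $w(t)=e^{\alpha t}W(e^t)$ is bounded. By Lemma \ref{ODE}, $w\to C_N$ as $t\to+\infty$. The convergence is exponential, since this equilibrium is hyperbolic by Lemma \ref{Roots}.

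We need the linearizations at $W$ and at $\omega_*$:
\begin{align}
(-\Delta)^m\phi-pW^{p-1}\phi&=0\qquad\text{in }\R^N,\ \phi\text{ radial},\label{In}\\
L_*\phi:=\cP\phi-pP(0)\rho^{-2m}\phi&=0\qquad\text{in }\Sp\cap\{\rho>0\}.\label{Out}
\end{align}
In \eqref{In} we use the variable $s=|x|$, and call $s=0$ the regular end and $s=\infty$ the singular end. In \eqref{Out} the regular end is $s=\frac\pi2$ and the singular end is $s=0$.

In both cases $v=s^\alpha\phi$, as a function of $t=\ln s$, solves a linear equation whose coefficients converge exponentially to those of $P(\partial_t)-pP(0)$ at the singular end. By the theorem on asymptotic integration \cite[Chapter X]{Ha}, a nonzero solution of such an equation is asymptotic, together with its derivatives, to a nonzero solution of the limit equation. In view of Lemma \ref{Roots}, for $\phi\not\equiv0$ there are a root $\lambda$, an integer $l\ge0$ and $c\ne0$ such that
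\begin{equation}\label{Asy}
v^{(i)}(t)=t^l\big[\re(c\lambda^ie^{\lambda t})+o(e^{t\re\lambda})\big],\qquad0\le i\le2m .
\end{equation}
Here $c$ is real if $\lambda$ is real, and $l=0$ otherwise. We call $\lambda$ the \emph{leading root} of $\phi$.

The next proof uses a count of sign changes that is classical in the oscillation theory of two-term equations; see Elias \cite{El}.

\begin{lemma}\label{Osc}
Let $\phi\not\equiv0$ be either a solution of \eqref{In} with $\phi=O(|x|^{-\alpha})$ at infinity, or a solution of \eqref{Out} with $\phi=O(\rho^{-\alpha-\beta})$. Then the leading root of $\phi$ is $\lambda_*$, and $\phi$ does not vanish at the regular end.
\end{lemma}

\begin{proof}
For \eqref{In} put $M=s^{N-1}$ and $g_j=1$. For \eqref{Out} take $M$ as in \eqref{Lap}, and let $g_j$ be the solution of $(Mg_j')'=A_jMg_j$ which is regular at $\frac\pi2$, with $g_j(\frac\pi2)=1$ and $g_j'(\frac\pi2)=0$. Since $A_j>0$, we have $g_j\ge1$. The operator
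$$\mathcal D_j=(Mg_j)^{-1}\partial_s\,Mg_j^2\,\partial_s\,g_j^{-1}$$
equals $\Delta$ in the first case and $\Delta_\theta-A_j$ in the second. Set $\phi_0=\phi$, $\phi_{j+1}=\mathcal D_j\phi_j$, and
$$y_{2j}=\phi_j/g_j,\qquad y_{2j+1}=Mg_j^2\,y_{2j}'\quad(0\le j<m),\qquad y_{2m}=\phi_m .$$
Then $y_i'$ is a positive function times $y_{i+1}$, and $y_{2m}$ is a nowhere vanishing function times $y_0$. In particular no $y_i$ is identically zero. The $y_i$ are analytic up to and including the regular end. At a point $s$ where none of them vanishes, let $S(s)$ be the number of $i\in\{0,\dots,2m-1\}$ with $y_iy_{i+1}<0$.

\smallskip
{\it Monotonicity of $S$.} Let $a<b$ be two such points, and let $n_i$ be the number of distinct zeros of $y_i$ in $(a,b)$. There is a zero of $y_{i+1}$ between consecutive zeros of $y_i$. There is another before the first one if $y_iy_{i+1}(a)>0$, and another after the last one if $y_iy_{i+1}(b)<0$. If $n_i=0$ and both inequalities hold, then $n_{i+1}\ge1$. In all cases
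$$n_{i+1}\ge n_i-1_{\{y_iy_{i+1}(a)<0\}}+1_{\{y_iy_{i+1}(b)<0\}} .$$
Summing and using $n_{2m}=n_0$ gives $S(b)\le S(a)$.

\smallskip
{\it The regular end.} If $y_i$ vanishes at the regular end, then near that end $y_iy_{i+1}>0$ in case \eqref{In} and $y_iy_{i+1}<0$ in case \eqref{Out}. This applies to the $m$ odd indices, and also to $i=0$ if $\phi$ vanishes there. By monotonicity,
\begin{equation}\label{Cnt}
S\le m\ \text{ for \eqref{In}},\qquad S\ge m\ \text{ for \eqref{Out}},
\end{equation}
with strict inequality if $\phi$ vanishes at the regular end.

\smallskip
{\it The singular end.} Up to positive factors, the $y_i$ are the functions $v_{2j}=s^{a_j}\phi_j$ and $v_{2j+1}=s^{a_j+1}g_j(\phi_j/g_j)'$. They satisfy $v_0=v$ and
$$
v_{2j+1}=\Big(\partial_t-a_j-\frac{sg_j'}{g_j}\Big)v_{2j},\qquad
v_{2j+2}=\Big(\partial_t-a_j-1+\frac{s(Mg_j)'}{Mg_j}\Big)v_{2j+1}.
$$
By the Frobenius expansion, $sg_j'/g_j$ tends to $0$ or $2-N$. Also $sM'/M\to N-1$, and all $t$-derivatives of these two functions tend to zero. So the two operators converge, in some order, to $\partial_t-a_j$ and $\partial_t+N-2-a_j$. By \eqref{Asy}, for a suitable ordering $\gamma_0,\dots,\gamma_{2m-1}$ of the zeros of $P$,
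$$v_i=t^l\big[\re z_i(t)+o(e^{t\re\lambda})\big],\qquad z_i(t)=ce^{\lambda t}\prod_{k<i}(\lambda-\gamma_k).$$
If $\lambda$ is real, this gives $S=\iota(\lambda)$ near the singular end. If $\lambda$ is not real, let $t$ approach that end along an arithmetic progression of step $2\pi/\im\lambda$ on which no $z_i$ is purely imaginary. From $z_i$ to $z_{i+1}$ the argument increases by an angle in $(0,\pi)$, and the total increase is $\pi\iota(\lambda)$. So $\re z_i$ changes sign exactly $\iota(\lambda)$ times, and again $S=\iota(\lambda)$ at these points for large $|t|$.

\smallskip
For \eqref{In} the growth assumption gives $\re\lambda\le0$, so $\iota(\lambda)\ge m$ by Lemma \ref{Roots}. For \eqref{Out} it gives $\re\lambda\ge-\beta$, so $\iota(\lambda)\le m$. Comparing with \eqref{Cnt}, we find that $\iota(\lambda)=m$, that is $\lambda=\lambda_*$, and that $\phi$ does not vanish at the regular end.
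\end{proof}

We record three consequences. First, $x\cdot\nabla W+\alpha W=|x|^{-\alpha}w'(\ln|x|)$ is a nonzero solution of \eqref{In} with the required decay. Integrating \eqref{Asy}, we find $c_0\ne0$ such that, as $t\to+\infty$,
\begin{equation}\label{Wexp}
w(t)=C_N+\re(c_0e^{\lambda_*t})+o(e^{-\beta t}),\qquad w^{(i)}(t)=O(e^{-\beta t})\quad(1\le i\le2m).
\end{equation}
Second, let $X$ be the space of smooth functions $\phi$ on $\{\rho>0\}$ with $\rho^\alpha\phi$ bounded. Since $\re\lambda_*<0$, \emph{$L_*$ is injective on $X$}.

Third, put $\psi_z=\re(z\rho^{\lambda_*-\alpha})$ for $z\in\mathbb C$. Suppose that $L_*\psi_z=L_*\phi_z$ with $\phi_z\in X$ for both $z=1$ and $z=i$. The two functions $\psi_z-\phi_z$ are then linearly independent solutions of \eqref{Out} of size $O(\rho^{-\alpha-\beta})$. A nontrivial combination of them vanishes at $s=\frac\pi2$, contrary to Lemma \ref{Osc}. So we can fix $z_0$ with $|z_0|=|c_0|$ such that
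\begin{equation}\label{Chi}
\chi:=L_*\psi_{z_0}\notin L_*X .
\end{equation}

For $0<\ve<1$ define
$$W_\ve=\ve^{-\alpha}W(\rho/\ve),\qquad\sigma=(\ve^2+\rho^2)^{1/2},\qquad\chi_\ve=(\rho/\sigma)^{\alpha+2m}\chi,$$
and the norms
$$\|\phi\|_\ve=\sup\sigma^\alpha|\phi|,\qquad\|g\|_\ve'=\sup\sigma^{\alpha+2m}|g| .$$
The function $W_\ve$ is smooth on $\Sp$ and is comparable to $\sigma^{-\alpha}$, uniformly in $\ve$. By \eqref{Lap}, there are polynomials $q_i$ such that
\begin{equation}\label{Conj}
\rho^{\alpha+2m}\cP(\rho^{-\alpha}v)=P(\rho\partial_\rho)v+\rho^2\sum_{i=1}^{2m}q_i(\rho^2)(\rho\partial_\rho)^iv .
\end{equation}
There is no term with $i=0$, because $\omega_*$ solves \eqref{Sph}. It follows that $\rho^{\alpha+2m}\chi=O(\rho^{2-\beta})$. So $\chi_\ve$ is continuous on $\Sp$ and $\|\chi_\ve\|'_\ve\le C$.

We also have
\begin{equation}\label{Err}
\|\cP W_\ve-W_\ve^p\|_\ve'\le C\ve^\beta .
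\end{equation}
Indeed, for $\rho\ge\ve$ the weighted error is at most $C\rho^2(\ve/\rho)^\beta$, by \eqref{Conj}, \eqref{EF} and \eqref{Wexp}. For $\rho\le\ve$ it is at most $C\ve^2$, because in the variable $\theta'/\ve$ the coefficients of $\ve^{2m}\cP-(-\Delta)^m$ are $O(\ve^2)$ there.

\begin{lemma}\label{Lin}
For small $\ve$ and every continuous $g$, there is a unique pair $(\phi,\kappa)$, with $\phi$ continuous and $\kappa\in\R$, such that in the sense of distributions
\begin{equation}\label{LP}
\cP\phi-pW_\ve^{p-1}\phi=g+\kappa\chi_\ve\quad\text{on }\Sp,\qquad\phi|_{\rho=0}=0 .
\end{equation}
Moreover $\|\phi\|_\ve+|\kappa|\le C\|g\|'_\ve$, with $C$ independent of $\ve$.
\end{lemma}

\begin{proof}
The map
$$(\phi,\kappa)\mapsto\big(\phi-\cP^{-1}(pW_\ve^{p-1}\phi+\kappa\chi_\ve),\ \phi|_{\rho=0}\big)$$
is a compact perturbation of the identity, so it suffices to prove the estimate. Suppose that there are $\ve_k\to0$ and solutions with $\|\phi_k\|_{\ve_k}+|\kappa_k|=1$ whose data tend to zero in $\|\cdot\|'_{\ve_k}$. By interior $W^{2m,q}$ estimates, along a subsequence $\kappa_k\to\kappa$ and $\phi_k\to\phi\in X$ locally uniformly in $\{\rho>0\}$, with $L_*\phi=\kappa\chi$. By \eqref{Chi}, $\kappa=0$. By injectivity, $\phi=0$.

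Thus $\|\phi_k\|_{\ve_k}\to1$, and the supremum is attained at some $\rho_k\to0$. Let $\sigma_k=(\ve_k^2+\rho_k^2)^{1/2}$ and assume $\ve_k/\sigma_k\to b\in[0,1]$. Consider the radial functions $\Phi_k(y)=\sigma_k^\alpha\phi_k(\sigma_k|y|)$, $y\in\R^N$. A subsequence converges to a function $\Phi$, locally uniformly in $\R^N$ if $b>0$ and in $\R^N\setminus\{0\}$ if $b=0$. We have $|\Phi|\le(b^2+|y|^2)^{-\alpha/2}$, and $|\Phi|=1$ where $|y|^2=1-b^2$.

If $b>0$, then $\Phi(b\,\cdot)$ solves \eqref{In} and vanishes at the origin, contrary to Lemma \ref{Osc}. If $b=0$, then $v(t)=e^{\alpha t}\Phi(e^t)$ is a bounded nonzero solution of $P(\partial_t)v=pP(0)v$ on $\R$. This is impossible, since no root lies on the imaginary axis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
{\it Case 1: $d_n=1$.} Here $\alpha=\frac{n-1}2-m$ and
$$\cP=\prod_{l=1}^m\Big(-\Delta_\theta+\big(\tfrac{n-1}2-l\big)\big(\tfrac{n-1}2+l-1\big)\Big).$$
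This is the conformally covariant operator of order $2m$ on $\Sp$ \cite{Bra}, and $p$ is its critical exponent. The conformal images $C_n(\cosh\tau-\theta_n\sinh\tau)^{-\alpha}$, $\tau>0$, of the constant solution form an unbounded family of solutions of \eqref{Sph}.

\smallskip
{\it Case 2: $d_n>1$.} We first solve
\begin{equation}\label{NL}
\cP(W_\ve+\phi)-(W_\ve+\phi)^p=\kappa\chi_\ve,\qquad\phi|_{\rho=0}=0 .
\end{equation}
This is \eqref{LP} with $g=W_\ve^p-\cP W_\ve+\mathcal N(\phi)$, where
$$\mathcal N(\phi)=(W_\ve+\phi)^p-W_\ve^p-pW_\ve^{p-1}\phi .$$
On a ball $\|\phi\|_\ve\le\eta$, with $\eta$ small and independent of $\ve$, we have $|\phi|\le W_\ve/2$ and
$$\|\mathcal N(\phi)-\mathcal N(\tilde\phi)\|'_\ve\le C\eta\|\phi-\tilde\phi\|_\ve .$$
By \eqref{Err}, Lemma \ref{Lin} and the contraction principle, for small $\ve$ problem \eqref{NL} has a unique solution $(\phi_\ve,\kappa_\ve)$ with $\phi_\ve$ in this ball, and
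$$\|\phi_\ve\|_\ve+|\kappa_\ve|\le C\ve^\beta .$$
By elliptic compactness and uniqueness, $\kappa_\ve$ is continuous in $\ve$.

We now show that $\kappa_\ve$ changes sign. Fix a sign and choose $\ve_k\to0$ with $c_0\ve_k^{-i\xi_*}=\pm z_0$. By \eqref{Wexp}, $\ve_k^{-\beta}(W_{\ve_k}-\omega_*)\to\pm\psi_{z_0}$ locally uniformly in $\{\rho>0\}$. So the functions
$$\Psi_k=\ve_k^{-\beta}(W_{\ve_k}+\phi_{\ve_k}-\omega_*)$$
are locally bounded there. Subtracting the equation of $\omega_*$ from \eqref{NL} gives
$$\cP\Psi_k-V_k\Psi_k=\ve_k^{-\beta}\kappa_{\ve_k}\chi_{\ve_k},$$
where $V_k\to pP(0)\rho^{-2m}$ locally uniformly. Along a subsequence, $\ve_k^{-\beta}\kappa_{\ve_k}\to\bar\kappa$ and $\Psi_k\to\pm\psi_{z_0}+\phi$ with $\phi\in X$. In the limit $L_*\phi=(\bar\kappa\mp1)\chi$, so $\bar\kappa=\pm1$ by \eqref{Chi}.

Thus $\kappa_\ve$ takes both signs for arbitrarily small $\ve$, and it vanishes along a sequence $\ve\to0$. For these values, $\omega=W_\ve+\phi_\ve\ge W_\ve/2$ is a positive solution of \eqref{Sph}. It is smooth by elliptic regularity, and $\omega|_{\rho=0}=\ve^{-\alpha}W(0)\to\infty$.
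\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $m=2$. If (b) holds, then (a) and the last assertion follow from Theorem A and Theorem \ref{T2}. If $n\ge6$ and $p\ge\frac{n+3}{n-5}$, then (a) fails by Theorem \ref{T3}. The counterexamples for the remaining exponents are standard, and we recall them.

If $p=\frac{n+4}{n-4}$, equation \eqref{EF} with $N=n$ has positive nonconstant periodic solutions \cite{FK}. For the corresponding $u$, the function $|x|^\alpha u$ has no limit.

If $p<\frac n{n-4}$, then $\Gamma*(\Gamma^p1_{B_1})\le C\Gamma$ in $B_1$. For small $\ve$, monotone iteration gives a solution of $u=\ve\Gamma+\Gamma*(u^p1_{B_1})$ with $\ve\Gamma\le u\le2\ve\Gamma$ in $B_1$. It is an unbounded solution of \eqref{Bi}, and $|x|^\alpha u\to0$ because $\alpha>n-4$.

If $p=\frac n{n-4}$, then $P_n(\lambda)=\lambda R(\lambda)$ with $R(\lambda)=(\alpha-\lambda)(\alpha+2-\lambda)(\lambda+2)$. So the equation $P_n(\partial_t)w=|w|^p$ has a one-dimensional $C^1$ center manifold at $0$. On it, the coordinate $z=R(\partial_t)w$ satisfies $z'=|w|^p$ and $w=z/R(0)+o(z)$. An orbit starting from small $z>0$ therefore has $w>0$ and $w\asymp|t|^{-1/(p-1)}$ as $t\to-\infty$. Then $u=|x|^{-\alpha}w(\ln|x|)$ is again an unbounded solution of \eqref{Bi} with $|x|^\alpha u\to0$.
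\end{proof}

\end{document}
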